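# HOLOMORPHIC VECTOR BUNDLES OVER PARALLELIZABLE MANIFOLDS OF FINITE VOLUME

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We classify all holomorphic vector bundles over the quotient of a perfect complex Lie group by a lattice without $SL(2,\mathbb C)$-factor. The quotient need not be compact, and no condition at infinity is imposed.

## 1. Introduction

Let $\Gamma$ be a lattice in a simply-connected complex Lie group $G$ with $G=G'$, and let $X=G/\Gamma$. Winkelmann [18] classified the bundles over $X$ which come from essentially antiholomorphic representations of $\Gamma$. For semisimple $G$ and lattices without $SL(2,\mathbb C)$-factor he deduced a classification of the bundles admitting a flat connection. For compact $X$, Biswas [4] later studied bundles with a holomorphic connection, and Biswas, Dumitrescu and Lehn [5] the stability of flat bundles. In all these results a connection is assumed.

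We remove this assumption. *If the image of $\Gamma$ in the semisimple quotient of $G$ has no $SL(2,\mathbb C)$-factor, then every holomorphic vector bundle on $X$, and even every reflexive sheaf, is induced by an essentially antiholomorphic representation, unique up to conjugacy. For all other lattices there are non-flat bundles* (thm. 2). For instance, all holomorphic vector bundles on the open manifold $SL(n,\mathbb C)/SL(n,\mathbb Z[i])$ are flat if $n\ge3$, but not if $n=2$.

We start from an integral formula for the curvature of a Hermite-Einstein metric. It is in the spirit of the rigidity arguments of Matsushima [11] and Mok, Siu and Yeung [12], and of the Hodge-Riemann variants of the Bogomolov-Lübke inequality [7]. The main difficulty lies in the cusps, where a bundle may a priori behave arbitrarily. Existence theorems on open manifolds such as [15], [20] require a background metric which is controlled at infinity. We construct such a metric, so that thm. 1 is a Koecher principle for vector bundles. The tool is a weighted version of the integral formula which keeps its sign however fast the weight decays (prop. 1). Our treatment of singularities follows ideas of Bando and Siu [3], and subsheaves are produced by the method of Uhlenbeck and Yau [16].

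The radical of $G$ is handled by a separate argument on complex tori. For generic tori a related result is due to Verbitsky [17]. Our tori may be abelian varieties, and the action of $\Gamma$ replaces genericity.

## 2. Generalities

We write $G=S\ltimes N$ with $S$ semisimple and $N$ nilpotent. Then $\Gamma_N=\Gamma\cap N$ is cocompact in $N$ and the image $\Gamma_S$ of $\Gamma$ is a lattice in $S$. These groups are finitely generated. Until the last section we assume:

$(*)$ *No normal subgroup $S_0\simeq SL(2,\mathbb C)$ of $S$ meets $\Gamma_S$ in a lattice.*

Thus $\Gamma_S$ is virtually a product of irreducible lattices of rank at least two, and it projects densely to each $SL(2,\mathbb C)$-factor. By Margulis ([10], Ch. IX; see [18], Thm. 4), $\Gamma_S$ is arithmetic and $H^1(\Gamma_S,M)=0$ for every finite-dimensional complex representation $M$. Moreover each representation is a product of three commuting ones: a holomorphic, an antiholomorphic and a bounded one.

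A representation of $\Gamma$ is *essentially antiholomorphic* if $\rho=\rho_a\rho_b$, where $\rho_a$ is an antiholomorphic representation of $G$ and $\rho_b$ is a map with relatively compact image. We use the following facts from [18] (Props. 5, 7, 8, Cor. 3, Thm. 2, in the arXiv numbering).

1. The map $\rho_b$ is a representation commuting with $\rho_a$. Subrepresentations of $\rho$ are essentially antiholomorphic.
2. Essentially antiholomorphic representations which induce isomorphic holomorphic bundles are conjugate.
3. Homogeneous bundles have finite-dimensional spaces of sections. The sections of a flat bundle span a parallel, holomorphically trivial subbundle. Holomorphic functions on $X$ are constant.

If $G$ is semisimple, a bundle with a holomorphic connection is flat. Indeed it is homogeneous, so the lifts of the fundamental vector fields form a finite-dimensional extension of $\mathfrak g=\mathcal Lie\,G$, which splits by Levi's theorem.

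**Definition 1.** *A bundle is* standard *if it is induced by an essentially antiholomorphic representation with $\rho_b(\Gamma_N)$ finite.*

For semisimple $G$ every flat bundle is standard, since the holomorphic factor of a representation is removed by a change of frame on $G$.

**Lemma 1.** *Holomorphic homomorphisms between standard bundles are parallel. A bundle which becomes standard on a finite unramified covering is standard.*

*Proof.* The first assertion follows from facts 1–3. For the second we may take the covering to be Galois, given by $\Gamma_0\subset\Gamma$. By the first assertion the flat connection descends. If $\rho$ is its monodromy, then $\rho_a^{-1}\rho$ is relatively compact on each coset of $\Gamma_0$. □

We may therefore pass to finite coverings freely. In sections 3–7 the group $G$ is semisimple of dimension $n$. The letters $c,C$ denote positive constants.

## 3. An integral formula

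Let $K\subset G$ be a maximal compact subgroup and $\mathfrak p=i\mathfrak k$. Extend the Killing form from $\mathfrak p$ to a Hermitian product on $\mathfrak g$, and let $(e_i)$ be an orthonormal basis of $\mathfrak p$. Operators carry the Hilbert-Schmidt norm. Put $\partial_vf(x)=\partial_zf(\exp(-zv)x)|_{z=0}$, and let $\bar\partial_v$ be the conjugate vector field. Integrals are taken with respect to Haar measure.

In this frame a real $(p,p)$-form is a field of Hermitian operators on $\Lambda^p\mathfrak g$. For a real function $\varphi$ define
$$\partial_v\varphi=\langle v,\xi_\varphi\rangle,\qquad \partial_v\bar\partial_w\varphi=\langle L_\varphi v,w\rangle .$$
If $\varphi$ is $K$-invariant, then $\xi_\varphi\in\mathfrak p$. For a field $\eta\ge0$ of operators on $\mathfrak g$ put $\Lambda_\eta=\operatorname{tr}(\eta\,\cdot)$ and $\Delta_\eta\varphi=\Lambda_\eta L_\varphi$. If $\eta>0$, then $\Lambda_\eta$ is contraction with a Hermitian metric $\omega_\eta$. We omit the index if $\eta=1$.

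Let $\mathsf b$ be the boundary operator on $\Lambda\mathfrak g$, with $\mathsf b(u\wedge v)=[u,v]$ and $\mathsf b(u\wedge v\wedge w)=\sum_{\rm cyc}[u,v]\wedge w$. Let $\epsilon_v$ be exterior multiplication and $\iota_v$ its adjoint. A closed real $(p,p)$-current $\Sigma$ satisfies $\sum(\partial_i\Sigma)\iota_i=\Sigma\mathsf b$. Hence for every real $\kappa$ and every compactly supported function $\chi$,
$$\operatorname{Re}\int\operatorname{tr}\Big[\Sigma\,\big(\mathsf b+\sum\iota_i\partial_i\big)\big(\kappa\chi\mathsf b^*+\sum(\bar\partial_j\chi)\epsilon_j\big)\Big]=0.\tag{1}$$
Where $\chi=e^\varphi$, with $\xi=\xi_\varphi$ and $L=L_\varphi$, the operator multiplying $\Sigma$ is
$$\chi\,(\kappa\,\mathsf{bb}^*+\mathsf b\epsilon_\xi+\kappa\,\iota_\xi\mathsf b^*+\iota_\xi\epsilon_\xi+\operatorname{tr}L-L).\tag{2}$$
Here $L$ acts on $\Lambda^p\mathfrak g$ as a derivation.

For $p=2$ we always take $\kappa=\frac12$. We denote by $q(F)$ the real part of the trace of $\Lambda^2F$ times the bracket in (2). This is a quadratic form in the Hermitian operator $F$, depending on $\xi$ and $L$.

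Let $F_h$ be the curvature of a Hermitian holomorphic bundle. Expand $iF_h$ in an orthonormal basis of the Hermitian endomorphisms of a fiber. Its components are Hermitian operators $F^\nu$ on $\mathfrak g$, and the closed form $\operatorname{tr}(iF_h)^2$ corresponds to $2\sum\Lambda^2F^\nu$. The integrand of (1) is then $2\chi q(F_h)$, where $q(F_h)=\sum q(F^\nu)$.

## 4. An inequality for semisimple Lie algebras

Write a Hermitian operator as $F=P+Q$, with $P$ real symmetric and $Q$ imaginary skew-symmetric in the basis $(e_i)$. The map $\operatorname{ad}$ embeds $\mathfrak p$ isometrically into the space of the $Q$'s. Let $Q_0$ be the component of $Q$ orthogonal to $\operatorname{ad}\mathfrak p$. Put
$$q_0(F)=\operatorname{tr}(\Lambda^2F\,\mathsf{bb}^*),\qquad \mathcal CF=\sum\operatorname{ad}(e_i)F\operatorname{ad}(e_i),\qquad\mathcal K=1+2\mathcal C .$$

**Lemma 2.** *We have*
$$-2q_0(F)=\langle\mathcal KP,P\rangle+|Q_0|^2-(\operatorname{tr}P)^2.\tag{3}$$
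*On real symmetric operators, the kernel of $\mathcal K$ is spanned by the traceless ones supported on an ideal $\mathfrak{sl}_2$. On its orthogonal complement $\mathcal K\ge\frac13$.*

*Proof.* The Jacobi identity gives $\sum[e_i,v]\wedge[e_i,w]=-\mathsf b^*\mathsf b(v\wedge w)$. By Koszul's formula $\mathsf{bb}^*+\mathsf b^*\mathsf b$ is half the Casimir operator. Hence $\mathsf{bb}^*=\frac12$ on $\mathfrak g$ and $\mathsf{bb}^*=1-2\mathsf b^*\mathsf b$ on $\Lambda^2\mathfrak g$. It follows that
$$2q_0(F)=(\operatorname{tr}F)^2-|F|^2+2\sum\langle F,\operatorname{ad}e_i\rangle^2-2\langle\mathcal CF,F\rangle .$$
On skew-symmetric operators $\mathcal C$ corresponds to $\mathsf b^*\mathsf b$, which is half the projection onto $\operatorname{ad}\mathfrak g$. This gives (3).

The operator $\mathcal C$ vanishes on the blocks between different simple ideals. On the block of one ideal, $2-2\mathcal C$ is the Casimir operator of its tensor square. The largest eigenvalue belongs to twice the highest root and equals $2+2/h^\vee$, where $h^\vee$ is the dual Coxeter number. So $\mathcal K\ge1-2/h^\vee\ge\frac13$ unless the ideal is $\mathfrak{sl}_2$. In that case $\mathcal K$ is $3$ on scalars and $0$ on traceless symmetric operators. □

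For $0\ne\xi\in\mathfrak p$ let $a=|\xi|$ and $A=\operatorname{ad}\xi$. Let $A_+$ be the positive part of $A$, let $\ell=\operatorname{tr}A_+$, and let $\mu$ be the largest eigenvalue of $A$.

**Definition 2.** *The vector $\xi$ is* admissible *if $2\mu\le\ell$ and $3\mu^2\le a^2$.*

In this case $a^2=2\operatorname{tr}A_+^2\le2\mu\ell$, so $a\le\ell\le Ca$. Let $\Pi$ be the orthogonal projection onto $\mathbb C\xi$, and put
$$F'=(1-\Pi)F(1-\Pi),\qquad W=\big(\tfrac12+\ell-a^{-2}A^2-A_+\big)',\qquad\lambda(F)=\operatorname{tr}(WF).$$
On $\xi^\perp$ we have $\frac16+\frac\ell2\le W\le\frac12+\ell$. All constants in this section depend only on $\mathfrak g$.

**Lemma 3.** *Let $\xi$ be admissible and $L=A_+$. Then $q(F+x\Pi)=q(F)+x\lambda(F)$. If $\operatorname{tr}F=0$, and if either $\ell\le\frac1{10}$ or $\lambda(F)=0$, then*
$$-q(F)\ge c\,(a|F|^2+a^2|F'|^2).$$

*Proof.* Let $A_*=2A_+-A$ be the absolute value of $A$. Write $P\xi/a=z\xi/a+f$ with $f\perp\xi$, and put
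$$\sigma=\operatorname{tr}P',\quad p=\langle A,Q\rangle,\quad u=\langle A_*,P\rangle,\quad v=2a^{-2}\langle A^2,P\rangle,\quad w=\sigma-v .$$
Thus $2\lambda(F)=w+2\ell\sigma-u-p$. Braces denote anticommutators. From $\mathsf b\epsilon_\xi=A-\epsilon_\xi\mathsf b$ we obtain
$$Y(P,Q):=\operatorname{Re}\operatorname{tr}(\Lambda^2F\,\mathsf b\epsilon_\xi)=p\operatorname{tr}P-\langle P,\{A,Q\}\rangle-\langle\operatorname{ad}(P\xi),Q\rangle\tag{4}$$
and
$$q(F)=\tfrac12q_0(F)+\tfrac32Y+a^2\operatorname{tr}\Lambda^2F'+\ell\operatorname{tr}\Lambda^2F-\operatorname{tr}F\operatorname{tr}(A_+F)+\operatorname{tr}(A_+F^2).\tag{5}$$

For $Q=i(\xi x^t-x\xi^t)$ we have $p=0$ and the last two terms of (4) cancel. Hence $Y(P,Q)=Y(P,Q')$. For $\psi\in\mathfrak p$ we have $\mathcal C(\xi\psi^t)=A\operatorname{ad}\psi$. With $B=\frac12(\xi\psi^t+\psi\xi^t)$ and $q_0$ polarized, (3) and (4) therefore give
$$Y(P,\operatorname{ad}\psi)=2q_0(P,B),\qquad4q_0(B)=\langle\xi,\psi\rangle^2-a^2|(\operatorname{ad}\psi)'|^2,\qquad2q_0(P,\Pi)=w.\tag{6}$$
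The first assertion follows from (4)–(6).

Now let $\operatorname{tr}F=0$, so that $z=-\sigma$. Since $\operatorname{tr}(AF^2)=\langle P,\{A,Q\}\rangle$, formula (5) becomes
$$\begin{aligned}-4q={}&-2q_0(P)+|Q_0|^2-4Y+2a^2(|F'|^2-\sigma^2)\\&+2\ell|F|^2-2\operatorname{tr}(A_*F^2)+2\langle\operatorname{ad}(P\xi),Q\rangle .\end{aligned}\tag{7}$$
Decompose $Q'=(\operatorname{ad}\psi)'+Q_1$ with $Q_1=Q_1'$ orthogonal to $\operatorname{ad}\mathfrak p$. Then $p=\langle\xi,\psi\rangle$. Also $\langle Q_0,Q_1\rangle=\langle Q,Q_1\rangle=|Q_1|^2$, whence $|Q_0|\ge|Q_1|$. There is an orthogonal decomposition $Q=pa^{-2}A+Q_1+Q_2$.

The operator $P_1=P+2B-(2p-w)\Pi$ has trace $w$, and $P_1'=P'$. Completing the square by means of (3) and (6) gives
$$-2q_0(P)-4Y=\langle\mathcal KP_1,P_1\rangle+w^2-4pw+2p^2-2a^2|(\operatorname{ad}\psi)'|^2+4\langle P_1,\{A,Q_1\}\rangle .$$
The diagonal blocks of $Q_1$ at the ideals $\mathfrak{sl}_2$ vanish, so $\{A,Q_1\}\perp\ker\mathcal K$. By lemma 2 the last term is at least $-8\mu s|Q_1|$, where $s^2=\min(|P'|^2,3\langle\mathcal KP_1,P_1\rangle)$.

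Since $A_*\le\frac\ell2(1-\Pi)$, the second line of (7) is at least
$$\ell\,(|P'|^2+3|f|^2+2\sigma^2+|Q|^2)-2\sigma p-2a|f||Q_2| .$$
We add up, using $a\le\ell$, $u^2\le a^2|P'|^2$ and $v^2\le4\mu^2a^{-2}|P'|^2\le\frac43|P'|^2$:
$$\begin{aligned}-4q\ge{}&\Big[\tfrac13s^2+(a^2+\tfrac\ell5)|P'|^2+(1+2a^2+\ell)|Q_1|^2-8\mu s|Q_1|\Big]\\&+\Big[3\ell|f|^2+\ell|Q_2|^2-2\ell|f||Q_2|\Big]+\Psi,\end{aligned}$$
$$\Psi=w^2-4pw+(2+\ell^{-1})p^2+2(\ell-\ell^2)\sigma^2-2\sigma p+u^2+\tfrac35\ell v^2 .$$
By admissibility $\frac13+a^2+\frac\ell5\ge2.4\,\mu$ and $1+2a^2+\ell\ge6.8\,\mu$, and $2.4\cdot6.8>16$. So each bracket dominates a fixed multiple of its positive terms.

**Claim 1.** $\Psi\ge c(1+\ell^{-1})p^2$.

*Proof.* If $\ell\le\frac1{10}$, then $\Psi\ge0.8\,p^2/\ell+1.8\,\ell\sigma^2-2\sigma p$, which suffices. If $\lambda(F)=0$, then $u=(1+2\ell)\sigma-v-p$. In the variables $(\sigma,p,v)$ the matrix of $\Psi$ is then
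$$\begin{pmatrix}2+6\ell+2\ell^2&-4-2\ell&-2-2\ell\\-4-2\ell&3+\ell^{-1}&3\\-2-2\ell&3&2+\frac35\ell\end{pmatrix}.$$
Its second and third leading minors are
$$\tfrac2\ell\big((1-\ell)^2+\ell^2+\ell^3\big)>0,\qquad\tfrac25\big((\ell-1)^2(3\ell+7)+1\big)>0 .$$
The cofactor of the middle entry is at most $C(\ell+\ell^3)$. The claim follows. □

Thus $-q\ge c(a|F|^2+a^2|P'|^2)$, which proves the lemma for $a\le1$. For $a\ge1$ combine this with the bound $-q\ge\frac12a^2(|F'|^2-\sigma^2)-Ca|F|^2$, which is clear from (5). □

**Proposition 1.** *There exist $\varepsilon>0$ and a smooth function $\theta\ge0$, zero on $[0,\frac1{20}]$ and constant on $[\frac1{10},\infty)$, with the following property. Let $\xi$ be admissible and*
$$L=A_++E-\delta\,\xi\xi^*,\qquad|E|\le\varepsilon a,\quad|\delta|\le\varepsilon,\qquad\eta=1+\theta(\ell)W .$$
*Then $\Lambda_\eta F=0$ implies $-q(F)\ge c\min(a,1)|F|^2$.*

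*Proof.* Put $\tau=\operatorname{tr}F=-\theta\lambda(F)$, $F_0=F-\tau\Pi$ and $\|F\|^2=a|F_0|^2+a^2|F'|^2$. First let $L=A_+$. Then $q(F)=q(F_0)-\theta\lambda(F)^2$.

If $\ell\ge\frac1{10}$, subtract from $F_0$ a multiple of $1-n\Pi$ so as to annihilate $\lambda$. This multiple has norm $\|\cdot\|\le C|\lambda(F)|$, and $|q|\le C\|\cdot\|^2$ on traceless operators. Lemma 3 gives $q(F_0)\le-c\|F\|^2+C\lambda(F)^2$. If the constant value of $\theta$ is large, we get $q(F)\le-c\|F\|^2$. For $\ell\le\frac1{10}$ the same follows directly from lemma 3.

We have $|\tau|\le Ca|F'|$, so $\|F\|^2\ge c\min(a,1)|F|^2$ and
$$a|\Lambda^2F|\le Ca(|F_0|^2+|\tau||F'|)\le C\|F\|^2 .$$
The terms $E$ and $\delta\xi\xi^*$ change $q(F)$ by at most $C\varepsilon(a|\Lambda^2F|+a^2|F'|^2)\le C\varepsilon\|F\|^2$. □

## 5. An exhaustion function

**Proposition 2.** *After passing to a finite covering, and for a suitable $K$, there is a smooth $K$-invariant exhaustion function $t\ge0$ on $X$ with the following properties.*

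1. *Outside a compact set, $\xi_{-t}$ is admissible, $c\le|\xi_{-t}|\le C$, and $(\operatorname{ad}\xi_{-t})_+$ is smooth.*
2. *$L_{-t}-(\operatorname{ad}\xi_{-t})_+\to0$ at infinity.*
3. *$e^{mt}$ is integrable for small $m>0$.*

*Proof.* If $X$ is compact, take $t=0$. Otherwise we may split off the cocompact irreducible factors of $\Gamma$, on which $t$ will not depend. Then $G=\mathbf G(\mathbb R)$ for a $\mathbb Q$-group $\mathbf G$, and $\Gamma$ is arithmetic and preserves a lattice $\mathfrak g_{\mathbb Z}$ in the real Lie algebra $\mathfrak g$.

Let $\mathfrak a\subset\mathfrak p$ be the Lie algebra of a maximal $\mathbb Q$-split torus. Let $\alpha_i$ be the simple roots and $P_i$ the standard maximal rational parabolic subgroups, with nilradicals $\mathfrak n_i$. Let $k_i\lambda_i$ be the weight of $\mathfrak a$ on $\Lambda^{\rm top}_{\mathbb R}\mathfrak n_i$, where $k_i>0$ is chosen so that $\lambda_i=1$ at the point where all $\alpha_j=1$. Then
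$$\alpha_i=\sum_jc_{ij}\lambda_j,\qquad c_{ij}\le0\ \ (j\ne i),\qquad\sum_jc_{ij}=1.\tag{8}$$
For a rational conjugate $P$ of $P_i$ let $v_P$ generate $\Lambda^{\rm top}(\mathfrak n_P\cap\mathfrak g_{\mathbb Z})$. The functions
$$y_i(g)=-k_i^{-1}\log\min_P\|gv_P\|$$
are defined on $K\backslash X$.

By reduction theory [6], each point of $X$ has a representative $g=k\exp(-H)wb$. Here $k\in K$, $H\in\mathfrak a$ with all $\alpha_j(H)\ge-C$, and $b$ lies in a finite subset of $\mathbf G(\mathbb Q)$. The element $w$ lies in a compact subset of $\bigcap P_j$, and $\exp(-H)w\exp(H)$ is bounded.

The vectors $bv_P$ lie in a fixed rational lattice in the module generated by $v_{P_i}$. Apart from the highest one, the weights of this module have the form $k_i\lambda_i-\sum m_j\alpha_j$ with $m_j\ge0$ and $m_i\ge1$. Consequently $y_i=\lambda_i(H)+O(1)$. Moreover, if $\alpha_i(H)$ is large, then near $g$ the minimum is attained only at $P=b^{-1}P_ib$.

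In the latter case $-y_i(g'g)$ equals, for $g'$ near $e$ and up to an additive constant, a positive multiple of $\log\|g'v\|^2$. Here $v$ is the highest weight vector spanning $\Lambda^{\rm top}_{\mathbb C}\operatorname{Ad}(k)\mathfrak n_i$. For a unit highest weight vector of weight $\lambda$, this logarithm has $\xi=-\lambda$ and Levi form $\|xv\|^2-|\langle xv,v\rangle|^2$. The latter has eigenvalue $\langle\lambda,\alpha\rangle$ on $\mathfrak g_{-\alpha}$ for $\alpha>0$ and vanishes on the Borel subalgebra. Therefore
$$L_{-y_i}=(\operatorname{ad}\xi_{-y_i})_+ ,$$
and the vectors $\xi_{-y_i}$ in question have fixed lengths and lie in one closed chamber of $\operatorname{Ad}(k)\mathfrak a$.

Outside a compact set define
$$t=\int\max_i(r_iy_i)\,\varrho(r)\,dr,$$
where $\varrho$ is a smooth probability density supported in $\{1\le r_i\le1+\delta\}$. As a function of $y$ on $\{\max y_i>0\}$, this is smooth, non-decreasing and homogeneous of degree one. Locally it involves only those $y_i$ with $(1+\delta)y_i\ge\max y_j$. For small $\delta$, (8) shows that the corresponding $\alpha_i(H)$ are large. So $t$ is smooth on $X$ near infinity. Its first derivatives in $y$ have sum between $1$ and $1+\delta$, and its second derivatives are $O(1/t)$. This proves 1 and 2, except for admissibility.

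The eigenvalue $\mu$ of $\xi=\xi_{-t}$ is the value of the highest root of some simple ideal, for a suitable ordering. If this ideal is not $\mathfrak{sl}_2$, the highest root is a sum of two distinct positive roots. If it is $\mathfrak{sl}_2$, then by $(*)$ the corresponding $\mathbb Q$-simple factor is $SL_2$ over a number field with at least two complex places. Its split torus is embedded diagonally, so $\mu$ occurs twice. In both cases $\ell\ge2\mu$ and $a^2\ge3\mu^2$.

Finally $t\asymp|H|$, and the Haar density on the Siegel set decays exponentially in $|H|$. □

Fix a large $t_0>0$. Consider a weight $\chi=\chi(t)$ with $m=-\chi'/\chi\ge0$. Then in (2)
$$\xi=m\,\xi_{-t},\qquad L=mL_{-t}-m'\,\xi_{-t}\xi_{-t}^* .$$
Thus prop. 1 applies wherever $t\ge t_0$, $m>0$ and $|m'|\le\varepsilon m^2$. If $X$ is compact, the region $t\ge t_0$ is empty and all estimates concerning it are void.

**Lemma 4.** *For a large fixed $M$ and all $T\ge t_0$ there are uniformly bounded fields $\varpi_T\ge0$, equal to $1$ on $\{t\le T\}$ and to $0$ on $\{t\ge T+M\}$, such that $\int\operatorname{tr}(\varpi_T\Sigma)=0$ for every closed real $(1,1)$-current $\Sigma$. In particular $X$ contains no hypersurface.*

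*Proof.* Let $\zeta$ be non-increasing, smooth on $(-\infty,1)$, equal to $1$ for $x\le0$ and to $(1-x)_+$ for $x\ge\frac12$. Use (1) with $p=\kappa=1$ and $\chi=\zeta((t-T)/M)^M$. Twice the operator (2) is
$$\varpi_T=2\chi\,\big(\tfrac12+2A+a^2(1-\Pi)+\operatorname{tr}L-L\big).$$
Admissibility gives $\frac12+2A+a^2(1-\Pi)\ge c(1+a^2(1-\Pi))$ and $\ell-A_+\ge\ell/2$. The first bound absorbs the term with $m'=O((1+m^2)/M)$. The second absorbs the error in prop. 2. □

The next proof uses the Peter-Weyl decomposition, as Akhiezer [1] did for compact quotients.

**Lemma 5.** *For every flat bundle $E$ on $X$ we have $H^1(X,E)=0$. Every holomorphic line bundle on $X$ has a flat Hermitian metric.*

*Proof.* Near infinity the Levi form of $e^{-t}$ has at least three positive eigenvalues, one from $\xi$ and two from $A_+$. So $X$ is compact or $(n-2)$-concave, and $H^1(X,E)$ is finite-dimensional by [2], Thm. 14.

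Since $G$ is Stein, this space equals $H^1(\Gamma,\mathcal O(G)\otimes M)$, where $M$ is the monodromy representation. Having finite codimension, the coboundaries are closed in the Fréchet space of cocycles. The cocycles which are finite under left translation by $K$ are dense. They take values in finite-dimensional $\Gamma$-modules and are therefore coboundaries. Hence $H^1(X,E)=0$.

Line bundles on $G$ are trivial, and $\mathcal O^*(G)=\mathbb C^*\times\exp\mathcal O_0$, where $\mathcal O_0$ consists of the functions with $K$-average zero. Thus
$$\operatorname{Pic}X=\operatorname{Hom}(\Gamma,\mathbb C^*)\times H^1(\Gamma,\mathcal O_0).\tag{9}$$
The first factor is finite and the second vanishes. □

## 6. Hermite-Einstein metrics

We first fix the weights. Let $M$ be large, and then $m_0>0$ small. Put
$$\chi_R=(e^{-m_0t/M}-e^{-m_0R/M})_+^M .$$
For this weight $m\ge m_0$ and $0\le m'\le m^2/M$. There is an $R_0$ such that $m\le2m_0$ and $\chi_R\asymp e^{-m_0t}$ on $\{t\le R-R_0\}$. We choose $m_0$ so that $e^{m_0t}$ is integrable and $m\le2m_0$ implies $\ell\le\frac1{20}$. For large $R$, prop. 1 then provides a smooth field $\eta=\eta_R\ge1$ on $\{t<R\}$ which equals $1$ on $\{t\le R-R_0\}$. Since $\eta\ge c\operatorname{tr}\eta$ on $\xi^\perp$,
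$$\Delta_\eta t\le-c\operatorname{tr}\eta\qquad(t_0\le t<R).\tag{10}$$

Let $\mathcal E$ be a reflexive sheaf of rank $r>0$. Let $Z$ be its singular set, or a point if $\mathcal E$ is locally free. Then $\operatorname{codim}Z\ge3$. Let $d$ be the distance to $Z$. Metrics on $\mathcal E$ are defined off $Z$.

**Theorem 1.** *Assume that $\mathcal E$ has no coherent subsheaf of rank strictly between $0$ and $r$. Then it has a metric $h$ with*
$$\Lambda F_h=0,\qquad\int_X|F_h|^2e^{-m_0t}<\infty,$$
*such that the current $\operatorname{tr}F_h^2$ is closed on $X$.*

We use the solution of the Dirichlet problem ([8] in the Kähler case, [19] in general). On a compact Hermitian manifold with non-empty boundary, the equation $\Lambda_\eta F_h=0$ has a smooth solution with arbitrary prescribed boundary values. Locally bounded sequences of solutions subconverge smoothly in the interior (see the local estimates in [20], §3).

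We also use Siu's inequality. If $h=ke^s$ and $u=\log(\frac1r\operatorname{tr}e^s)$, then for all $\eta\ge0$
$$\Delta_\eta u\ge-|\Lambda_\eta F_h|-|\Lambda_\eta F_k|.\tag{11}$$
If $\operatorname{tr}s=0$, then $u\ge0$ and $|s|\le C(1+u)$.

We need a background metric $k$. By Hironaka's theorem there is a locally finite sequence of blow-ups over $Z$ after which $\mathcal E$ modulo torsion is locally free. Choose a smooth metric there. Using lemma 5, rescale it off $Z$ so that its determinant is flat. Then $F_k$ is still smooth on the modification, so $\operatorname{tr}F_k^2$ is locally integrable and closed on $X$.

On each relatively compact set there is a function $\psi$, smooth off $Z$, with
$$0\le\psi\le C(1+|\log d|),\qquad|\Lambda_\eta F_k|\le C\operatorname{tr}\eta-\Delta_\eta\psi\quad\text{for all }\eta\ge0.\tag{12}$$
Indeed one takes $\psi=C-C\log|\sigma_D|$, where $\sigma_D$ defines an exceptional divisor $D$ with $-D$ relatively ample. No uniformity at infinity is claimed.

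Locally $\{d<\delta\}$ has volume $O(\delta^6)$. Integrating (12) against a cut-off function supported in $\{\delta/2<d<3\delta\}$, we get locally
$$\int_{\delta<d<2\delta}|F_k|=O(\delta^3).\tag{13}$$
This also holds for any metric with locally square-integrable curvature.

**Lemma 6.** *Let $U\subset X$ be open and $\eta>0$ on $U$. Let $k'$ be a metric over $U$ satisfying (13), with $\operatorname{tr}F_{k'}^2$ locally integrable and closed. Let $h=k'e^s$ satisfy $\Lambda_\eta F_h=0$ and, locally, $s=O(1+|\log d|)$.*

*Then $F_h\in L^2_{\rm loc}(U)$ and $\operatorname{tr}F_h^2$ is closed on $U$. For test functions $\zeta,\zeta'\ge0$ with $|\partial\bar\partial(\zeta\omega_\eta^{n-2})|\le\zeta'$,*
$$\int\zeta|F_h|^2\le C(n,r)\int\Big(\zeta|\operatorname{tr}F_{k'}^2|+\zeta'|s||F_{k'}|+|\Delta_\eta^*\zeta'||s|^2\Big),\tag{14}$$
*where norms, volume and adjoint refer to $\omega_\eta$.*

*Proof.* We use the convexity underlying Donaldson's functional. Along the path $k'e^{xs}$, $0\le x\le1$, the curvature satisfies $\frac d{dx}F_x=\bar\partial\nabla_x^{1,0}s$. So the forms
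$$\gamma_x=\operatorname{tr}\big(s(iF_x-iF_{k'})\big)+\tfrac x2\,i\partial\bar\partial|s|^2$$
have derivative $i\operatorname{tr}(\nabla_x^{1,0}s\wedge\bar\partial s)\ge0$, and $0\le\gamma_x\le\gamma_1$. Off $Z$ the Bott-Chern formula reads
$$\operatorname{tr}(iF_h)^2-\operatorname{tr}(iF_{k'})^2=-2i\partial\bar\partial\beta,\qquad\beta=\operatorname{tr}(s\,iF_{k'})+\int_0^1\gamma_x\,dx.\tag{15}$$
Bounding $\gamma_1$ by its trace, we get $\int\zeta'|\beta|\le C\int(\zeta'|s||F_{k'}|+|\Delta_\eta^*\zeta'||s|^2)$ whenever $\zeta'$ vanishes near $Z$. In particular $\int_{\delta<d<2\delta}|\beta|=O(\delta^3\log^2\delta)$ locally, and the bound extends to all $\zeta'$.

Now test (15) against forms multiplied by a cut-off function which vanishes on $\{d<\delta\}$ and has second derivatives $O(\delta^{-2})$. The terms containing derivatives of this function tend to zero. For the test form $\zeta\omega_\eta^{n-2}$ we obtain (14), because $\operatorname{tr}(iF_h)^2\wedge\omega_\eta^{n-2}=-c|F_h|^2\omega_\eta^n$. For arbitrary test forms we then find that (15) holds on $U$ as an equation of currents. □

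**Proposition 3.** *Let $B\subset\{t<t_0\}\setminus Z$ be a closed ball. There is a metric $k_1$ on $\mathcal E$ with flat determinant such that $\Lambda F_{k_1}=0$ outside a small neighbourhood of $B$, the current $\operatorname{tr}F_{k_1}^2$ is closed, and $\int|F_{k_1}|^2e^{-m_0t}<\infty$.*

*Proof.* Fix $R$, and exhaust $\{t<R\}\setminus Z$ by smooth relatively compact domains $D\supset B$. Solve $\Lambda_\eta F_h=0$ on $D\setminus B$ with boundary values $k$, where $\eta=\eta_R$. By the maximum principle $\operatorname{tr}s=0$. Extended by zero, $u$ satisfies $\Delta_\eta u\ge-|\Lambda_\eta F_k|$ weakly on $\{t<R\}$.

By (10) and (12), for large $C_R$ the compactly supported function $v=(u-\psi-C_Rt-1)_+$ has $\Delta_\eta v\ge0$ on $\{t>t_0\}$. Everywhere $\Delta_\eta v$ is bounded below independently of $D$. So $v$ attains its maximum in $\{t\le t_0\}$. Since $v=0$ on $B$, the weak Harnack inequality for $\max v-v$ bounds this maximum independently of $D$.

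In the limit we get a solution $h=h_R$ on $\{t<R\}\setminus B$ with $|s|\le C_R(1+|\log d|)$. Its function $u$, extended by zero to $B$, satisfies the same weak inequality. Lemma 6 applies to $h$.

Let $U$ be a connected relatively compact neighbourhood of $\{t\le t_0+3\}$, and put $I=1+\int_Uu$. From now on $C$ does not depend on $R$.

**Claim 2.** $\displaystyle\int_{t_0\le t\le R-R_0}|F_h|^2e^{-m_0t}\le CI^2$.

*Proof.* The mean value inequality for $(u-\psi)_+$, with $\psi$ chosen for $U$, gives $u\le\psi+CI$ on $\{t\le t_0+2\}$. By (14),
$$\int_{t_0\le t\le t_0+1}|F_h|^2\le CI^2 .$$
Near $t=R$ the field $\eta$ and its derivatives grow like fixed powers of $(R-t)^{-1}$. So (14) also gives $\int_{t_0\le t\le R-\delta}|F_h|^2=O(\delta^{-M_0})$ for fixed $R$, where $M_0$ depends only on $n$. We may assume $M>M_0+2$.

Apply (1) to $\operatorname{tr}F_h^2$ and $\chi=\zeta(t)\chi_R$, where $\zeta$ rises from $0$ to $1$ on $[t_0,t_0+1]$. This is legitimate, since an additional cut-off at $t=R-\delta$ causes an error $O(\delta^{M-2-M_0})$. The region $t\le t_0+1$ contributes $O(I^2)$. On the rest $q(F_h)\le-c|F_h|^2$ by prop. 1. □

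**Claim 3.** *As $R\to\infty$, the functions $u$ are bounded in $L^1_{\rm loc}(X)$.*

*Proof.* On $\{t<R-R_0\}$ the distribution $\nu=\Delta u+|\Lambda F_k|$ is a positive measure. Let $U\Subset U'\Subset\{t<T\}$ with $U'$ connected. Adding to $u$ the Green potential of $\nu$ on $U'$ gives a non-negative superharmonic function, which equals that potential on $B$. The weak Harnack inequality yields
$$\int_Uu\le C_U\,\nu(\{t<T\}).\tag{16}$$
(If $X$ is compact, use its Green operator and $\int|\Delta u|\le2\nu(X)$.)

Off $B$, inequality (11) holds across $Z$, by the cut-offs used in lemma 6. Apply lemma 4 to $L_u$, and use (11) with $\eta=\varpi_T$ on $\{t\ge T\}$. By claim 2 and the Cauchy-Schwarz inequality, for $R>T+M+R_0$,
$$\nu(\{t<T\})\le C_T+C\int_{T\le t\le T+M}|F_h|\le C_T+C\Big(\int_{t\ge T}e^{m_0t}\Big)^{1/2}I .$$
The coefficient of $I$ tends to zero as $T\to\infty$. Together with (16) this bounds $I$. The same two inequalities then bound $\int u$ over every larger relatively compact set. □

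Hence locally $|s|\le C(1+|\log d|)$ uniformly in $R$. A subsequence of the $h_R$ converges to a solution of $\Lambda F=0$ on $X\setminus B$, which satisfies lemma 6 and the bound of claim 2. Interpolating with $k$ near $B$ gives $k_1$. □

*Proof of thm. 1.* Exhaust $X\setminus Z$ by smooth domains $D_j$, and solve $\Lambda F_{h_j}=0$ on $D_j$ with boundary values $k_1$. Write $h_j=k_1e^{s_j}$ and extend $u_j$ by zero. Then $\Delta u_j\ge-f$, where $f=|\Lambda F_{k_1}|$ is bounded with compact support. Thus $I_j=\max u_j$ is attained in a fixed compact set. By the weak Harnack inequality, $I_j-u_j$ is bounded in $L^1_{\rm loc}$.

Suppose that $I_j\to\infty$. We follow [16]. The endomorphisms $b_j=\frac1re^{s_j-I_j}$ satisfy $0<b_j\le1$. For $0<x\le1$ ([9], Lemma 3.4.4),
$$x^{-1}\Delta\operatorname{tr}b_j^x\ge|b_j^{-x/2}\nabla^{1,0}_{k_1}b_j^x|^2-Cf .$$
As $\det e^{s_j}=1$, the function $\operatorname{tr}b_j^x$ takes its minimum at every point of $\partial D_j$. Integration therefore gives $\int_{D_j}|b_j^{-x/2}\nabla^{1,0}_{k_1}b_j^x|^2\le C$, uniformly in $j$ and $x$.

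By [16] (see [9], §3.4), this estimate implies that a subsequence converges almost everywhere to some $b$, and that $\lim_{x\to0}(1-b^x)$ is a weakly holomorphic projection of class $W^{1,2}_{\rm loc}$. Such a projection defines a coherent subsheaf. These steps are local on $X\setminus Z$. We have $\det b=0$, and $b\ne0$ almost everywhere because $\operatorname{tr}b_j=e^{u_j-I_j}$. So the subsheaf has rank strictly between $0$ and $r$. Its saturation extends across $Z$, by Levi's extension theorem applied to the Plücker coordinates. This contradicts the hypothesis.

Hence a subsequence of the $I_j$ is bounded, and we obtain a solution $h=k_1e^s$ with $s$ bounded. Apply lemma 6 with $k'=k_1$ and with cut-off functions of $t$. It shows that $\operatorname{tr}F_h^2$ is closed and that, uniformly in $j$,
$$\int_{j\le t\le j+1}|F_h|^2\le C\int_{j-2\le t\le j+3}(1+|F_{k_1}|^2).$$
Multiply by $e^{-m_0j}$ and sum. □

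## 7. Construction of flat connections

**Proposition 4.** *Let $G$ be semisimple. Then $X$ has no analytic subset of codimension one or two, and every non-zero reflexive sheaf on $X$ contains a non-zero standard bundle as a subsheaf.*

*Proof.* A saturated subsheaf $\mathcal E$ of minimal positive rank is reflexive and has a metric $h$ as in thm. 1.

**Claim 4.** $q_0(F_h)=0$.

*Proof.* Fix $T>t_0$ and $0<\delta<m_0$. Choose a weight with $\chi(0)=1$, $m=\delta$ for $t\le T$, $0\le m'\le\varepsilon m^2$, and $m=m_0$ for large $t$. By thm. 1, formula (1) remains valid for this weight. On $\{t\ge T\}$ we have $q(F_h)\le0$ by prop. 1. On $\{t\le T\}$ we have $q=\frac12q_0+O(\delta)$. Letting $\delta\to0$ gives $\int_{t\le T}q_0(F_h)\ge0$. But $q_0\le0$ on traceless operators by lemma 2. □

By lemma 2, each $F^\nu$ is block diagonal with respect to the simple ideals of $\mathfrak g$, and its blocks are traceless. The block at an ideal $\mathfrak h\not\simeq\mathfrak{sl}_2$ lies in $\operatorname{ad}\mathfrak h$. For each simple ideal $\mathfrak h$ we modify the Chern connection $\nabla$ in the directions of $\mathfrak h$ so as to make it holomorphic.

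Suppose $\mathfrak h\not\simeq\mathfrak{sl}_2$. Write $\nabla_v$ for the derivative along $\partial_v$, and $\bar\nabla_u$ for the derivative along $\bar\partial_{\bar u}$, where $\bar u$ is the conjugate with respect to $\mathfrak k$. There is a complex linear map $\Phi$ from $\mathfrak h$ to the smooth endomorphisms of $\mathcal E$ such that
$$[\bar\nabla_u,\nabla_v]=-\Phi([u,v])\qquad(u\in\mathfrak g,\ v\in\mathfrak h).$$
Put $\alpha(u,v)=[\bar\nabla_u,\nabla_v+\Phi(v)]$. The Bianchi identity says that $\alpha(u,[u',v])=\alpha(u',[u,v])$.

By means of the Killing form, represent a scalar component of $\alpha$ as a linear map $J:\mathfrak g\to\mathfrak h$. If $\Omega$ is the Cartan $3$-form, the identity becomes $\Omega(Ju,u',v)=-\Omega(u,Ju',v)$. Moving $J$ once around the three arguments gives $J=-J$. So $\alpha=0$, that is, $\nabla_v+\Phi(v)$ is holomorphic.

Suppose $\mathfrak h\simeq\mathfrak{sl}_2$, and let $H$ be the product of the other factors of $G$. By $(*)$ all $H$-orbits in $X$ are dense. Let $\mathcal W$ be the $*$-algebra of smooth endomorphisms on $X\setminus Z$ which are parallel along these orbits. Their pointwise scalar products are constant, so $\mathcal W$ is finite-dimensional.

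Since the mixed curvature vanishes, the derivatives along the real vector fields of $\mathfrak h$ preserve $\mathcal W$, and their curvature lies in $\mathcal W$. Together with the skew-Hermitian part $\mathfrak w$ of $\mathcal W$ they span a real Lie algebra, an extension of $\mathfrak h$ by $\mathfrak w$. By Levi's theorem it splits. Thus along $\mathfrak h$ there is a flat connection $\nabla^0$ which differs from $\nabla$ by elements of $\mathfrak w$. It acts on $\mathfrak w$ by skew-symmetric operators, hence trivially, because $\mathfrak h$ is simple and non-compact. Therefore its $(1,0)$-derivatives commute with all $(0,1)$-derivatives of $\nabla$, and so are holomorphic.

We have obtained a holomorphic connection on $X\setminus Z$. It extends to $X$ by reflexivity. A coherent sheaf with a connection is locally free, so $\mathcal E$ is flat and hence standard by section 2.

Hypersurfaces were excluded in lemma 4. Let $Y$ be irreducible of codimension two. At a smooth point, the density of the current $[Y]$ is a positive multiple of $-\Lambda^2F$, for any indefinite $F$ supported on the normal plane. We may choose $|F|=1$ and $\Lambda_\eta F=0$. Formula (1) for $\chi_R$ and prop. 1 show that $e^{-m_0t}$ is integrable over $Y$.

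The proof of claim 4 now gives $q_0(F)=0$ for the traceless choices of $F$. Such an $F$ has rank two, whereas non-zero inner derivations of a simple Lie algebra other than $\mathfrak{sl}_2$ have rank at least four. By lemma 2 the normal planes lie in an ideal $\mathfrak{sl}_2$. So $Y$ is invariant under the corresponding group $H$, whose orbits are dense. This is impossible. □

## 8. Torus fibrations

We return to $G=S\ltimes N$. By Sakane's theorem [13], the nilmanifold $X_N=N/\Gamma_N$ satisfies $H^*(X_N,\mathcal O)=H^*(\bar{\mathfrak n})$. Since $G=G'$, the $S$-module $\mathfrak n/\mathfrak n'$ has no trivial constituent.

**Lemma 7.** *An extension of standard bundles is standard.*

*Proof.* Let $E$ be the relevant Hom-bundle, with monodromy $M$. On a finite covering we have $\rho_b(\Gamma_N)=1$, by Selberg's lemma. Since $\rho_a(N)$ is unipotent, the five lemma gives $H^i(X_N,E)=H^i(\bar{\mathfrak n},M)$. So the direct images of $E$ on $S/\Gamma_S$ are the standard bundles with these fibers. By lemmas 5 and 1, the Leray sequence embeds $H^1(X,E)$ into
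$$H^1(\bar{\mathfrak n},M)^\Gamma=H^1(\bar{\mathfrak n},M^{\rho_b})^S=H^1(\bar{\mathfrak g},M^{\rho_b}).$$
Each class on the right is realized by an extension of the antiholomorphic parts which commutes with the bounded parts, that is, by a standard extension. □

Assume $N\ne\{e\}$. Let $V$ be minimal among the non-zero $S$-invariant complex subspaces of the center of $N$ for which $V_{\mathbb Z}=V\cap\Gamma$ is a lattice. Put $T=V/V_{\mathbb Z}$, and let $\pi:X\to X_1=G/V\Gamma$ be the resulting fibration.

By the Borel density theorem, the image of $S$ in $GL_{\mathbb R}(V)$ is the Zariski closure of the image of $\Gamma$, so it is defined over $\mathbb Q$. The isotypic components of $V_{\mathbb Q}$ span complex subspaces, so there is only one. Hence the irreducible constituents of $V$ are Galois conjugate. They have a common dimension $e$, and their highest weights have equal length. We record three observations.

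(a) *If $e=1$, classes of positive degree in $H^*(X,\mathbb R)$ vanish on $T$.* Here $V$ is central and contained in $N'$, so $H_1(T,\mathbb R)$ maps to zero in $H_1(X,\mathbb R)$. Now $T$ acts on $X$, and $H_1(T)$ generates the Pontryagin ring of $T$.

(b) *A real $(p,p)$-class on $T$ which comes from $X$ is a Hermitian form on $\Lambda^pV$ factoring through the projection to $(\Lambda^pV)^S$.* Indeed it is invariant under $\Gamma$, hence under $S$.

(c) *If $e=2$, let $V=\bigoplus V_b$ be the isotypic decomposition under $S$. Then each $V^b=\bigoplus_{b'\ne b}V_{b'}$ is dense in $T$.* The $V_b$ belong to different $SL(2,\mathbb C)$-factors, and $V^b\ne0$ because $\Gamma$ projects densely to each of them. The Lie algebra of the closure of $V^b$ is an $S$-invariant real subspace. It is complex, because the real algebra generated by $\mathfrak{sl}_2(\mathbb C)$ on $\mathbb C^2$ contains $i$. By minimality it equals $V$.

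**Lemma 8.** *For every $m\ge1$ some subgroup of finite index in $\Gamma$ meets $V$ inside $mV_{\mathbb Z}$.*

*Proof.* Let $N_{\mathbb Q}$ be the rational hull of $\Gamma_N$. After conjugating $S$ by an element of $N$ we have $\Gamma_S\subset\Gamma N_{\mathbb Q}$. Indeed, by induction this holds modulo $V$. The remaining obstruction lies in $H^1(\Gamma_S,V/V_{\mathbb Q})$, which vanishes because $V/V_{\mathbb Q}$ is a direct sum of copies of $V_{\mathbb Q}$.

Let $D$ be the lattice in $N$ generated by the $j$-th roots of the elements of $\Gamma_N$. As $\Gamma$ is finitely generated, $\Gamma D=\Gamma_S\ltimes D$ for suitable $j$. Intersect $\Gamma$ with $\Gamma_S\ltimes D_0$, where $D_0\subset D$ is a sufficiently small characteristic subgroup of finite index. □

**Proposition 5.** *Assume that $X_1$ has no analytic subset of codimension one or two. Then the same is true of $X$. Moreover, for every reflexive sheaf $\mathcal E\ne0$ on $X$ there is a finite covering on which $\pi_*\mathcal E\ne0$ and $\pi^*\pi_*\mathcal E\to\mathcal E$ is injective.*

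*Proof.* An analytic set of codimension $p\in\{1,2\}$ maps onto $X_1$. It cuts out on a general fiber a cycle with non-zero class. This class is $\int|\nu_y|^2$, where $\nu_y$ is the exterior product of the conormal vectors at $y$. By (a) and (b) we have $e>1$, and each $\nu_y$ is $S$-invariant. So $p=e=2$, and each component of the cycle is invariant under some $V^b$. This contradicts (c).

For $g\in G$ let $\mathcal E_g$ be the pull-back of $\mathcal E$ under $T\to X$, $v\mapsto gv\Gamma$. Outside a proper analytic subset of $X_1$, the sheaves $\mathcal F^j=(\Lambda^j\mathcal E)^{**}$ are flat over $X_1$ with reflexive restrictions to the fibers. Let $G^\circ\subset G$ be the preimage of this open set. By (a) and (b), $c_1(\mathcal E_g)=0$ for $g\in G^\circ$. By semicontinuity, for each component $\operatorname{Pic}^\alpha$ of $\operatorname{Pic}T$ the set
$$\Sigma_{j,\alpha}=\{(g,L)\in G^\circ\times\operatorname{Pic}^\alpha:\operatorname{Hom}(L,\mathcal F^j_g)\ne0\}$$
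is analytic. It is proper over $G^\circ$.

**Claim 5.** *If the class $\alpha$ is $\Gamma$-invariant and the general fiber of $\Sigma_{j,\alpha}\to G^\circ$ is finite, then this fiber does not depend on $g$.*

*Proof.* Modulo $\Gamma$, the dominant components form a finite covering of an open subset of $X$. By the first assertion and the Remmert-Stein theorem, it is unramified outside a set of codimension at least three. By Hartogs' theorem its sheets are holomorphic maps $f:G\to\operatorname{Pic}^\alpha$, equivariant under a subgroup of finite index. The derivatives of $f$ along right-invariant vector fields are sections of the standard bundle with fiber $\bar V^*$. They are constant by lemma 1. Thus $df$ is a closed invariant form, and it vanishes since $G=G'$. □

Let $\mathcal P$ be the $\Gamma$-invariant set of classes $\alpha$ for which some $\Sigma_{j,\alpha}$ maps onto $G^\circ$. For very general $g$ no other class occurs. Describe flat metrics on $T$ by their dual forms $\eta$. Then a very general $\mathcal E_g$ is semistable for every positive definite $\eta$ in the closed convex cone
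$$\mathcal Z=\{\eta\ge0:\operatorname{tr}(\eta\alpha)\le0\text{ for all }\alpha\in\mathcal P\}.$$

**Claim 6.** *If $e=1$, a very general $\mathcal E_g$ is semistable for any given flat metric. If $e>1$, then $\mathcal Z$ contains $vv^*$ for every highest weight vector $v\in V$ of every Borel subgroup of $S$.*

*Proof.* Let $e=1$ and suppose the contrary. For a non-meagre set of $g$ the maximal destabilizing subsheaf has the same rank $j$ and the same class $\alpha\ne0$. Its determinant $L$ is the maximal destabilizing subsheaf of $\mathcal F^j_g$, and so is the only point of $\Sigma_{j,\alpha}$ over $g$. By claim 5, $L$ does not depend on $g$. Replacing $g$ by $gv$ shows that $L$ is translation invariant. Hence $\alpha=0$, a contradiction.

Let $e>1$ and $\eta>0$. Degrees of subsheaves of a fixed sheaf are bounded above. Thus $\operatorname{tr}(\gamma\eta\gamma^*\alpha)\le C$ for all $\gamma\in\Gamma_S$ and $\alpha\in\mathcal P$. Let $\lambda$ be the weight of $v$, and let $x\in S$ be the exponential of its Killing dual. All highest weights have equal length, so suitably rescaled powers $x^j$ converge to the projection $P_\lambda$ onto the $\lambda$-weight space.

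By Poincaré recurrence, $\Gamma_S$ contains elements $u_ix^{j_i}u_i'$ with $j_i\to\infty$ and $u_i,u_i'$ tending to the identity. Hence $P_\lambda\eta P_\lambda^*\in\mathcal Z$. Let $\eta$ tend to $vv^*$. □

For $e>1$ it follows that $\mathcal Z$ contains all $\eta\ge0$ which are invariant under a maximal compact subgroup $K\subset S$. For $e=2$ it also contains an open subset of the forms which are block diagonal for $\bigoplus V_b$.

**Claim 7.** *A very general $\mathcal E_g$ is an iterated extension of line bundles in $\operatorname{Pic}^0T$.*

*Proof.* Take a metric $\eta$ for which $\mathcal E_g$ is semistable. Let $\mathcal G_i$ be the reflexive hulls of its Jordan-Hölder quotients, and $Y$ the effective cycle of codimension two along which they differ from these quotients. By [3], the $\mathcal G_i$ have metrics with $\Lambda_\eta F=0$ and square-integrable curvature, which computes $c_1$ and $c_2$.

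It suffices to show that $F=0$ and $Y=0$. For then $\mathcal E_g$ is an extension of the required kind outside codimension three, and extension classes of vector bundles extend across such sets [14].

Averaging over $T$ expresses $c_2=c_2(\mathcal E_g)$ as a positive combination of forms $-\Lambda^2F^\nu$ with $\operatorname{tr}(\eta F^\nu)=0$. The $F^\nu$ come from the curvature and from the normal planes of $Y$. In an $\eta$-orthonormal basis, the contraction of $-\Lambda^2F^\nu$ is $(F^\nu)^2$ and its trace is $\frac12|F^\nu|^2$. So these combinations form a closed cone, and $\operatorname{tr}c_2=0$ implies $F=0$ and $Y=0$. By (a) this settles the case $e=1$.

Let $e\ge3$. Decompose $V$ orthogonally into irreducible summands for a $K$-invariant metric. Let $V_1$ be a sum of at most two of them. Take $\eta=1$ on $V_1$ and $\eta=\delta$ on $V_1^\perp$, rescale $\eta$ to $1$, and let $\delta\to0$. In the limit the restriction $\tilde c$ of $c_2$ to $\Lambda^2V_1$, extended by zero, equals $-\sum\Lambda^2F^\nu$ with traceless $F^\nu$.

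Let $\sigma$ run through an orthonormal basis of $(\Lambda^2V_1)^S$, regarded as skew matrices of norm one. By Schur's lemma $\sum\sigma\sigma^*\le\frac1e+\frac1{2e}$, and the first term is absent for odd $e$. Thus $\sum\sigma\sigma^*\le\frac38$. By (b),
$$\tfrac12\sum|F^\nu|^2=\operatorname{tr}\tilde c=\sum_\sigma\langle\tilde c\sigma,\sigma\rangle\le\sum_{\nu,\sigma}|F^\nu\sigma|^2\le\tfrac38\sum|F^\nu|^2 .$$
So $\tilde c=0$ for every $V_1$, and $\operatorname{tr}c_2=0$.

Let $e=2$. Choose a positive definite block diagonal $\eta\in\mathcal Z$ for which no non-zero integral block diagonal class has degree zero. By (b), $c_2$ vanishes on $\bigoplus_{b<b'}V_b\wedge V_{b'}$. The trace of $-2\Lambda^2F^\nu$ on this space is
$$\sum_b(\operatorname{tr}F^\nu_{bb})^2+\sum_{b\ne b'}|F^\nu_{bb'}|^2 .$$
Hence all $F^\nu$ are block diagonal with traceless blocks. It follows from (c) that $Y=0$, and from the choice of $\eta$ that $c_1(\mathcal G_i)=0$.

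As in section 7, the endomorphisms of $\mathcal G_i$ parallel along $V^b$ form a finite-dimensional $*$-algebra $\mathcal W$, which contains the curvature along $V_b$. The derivatives along $x\in V_b$ act on it by inner derivations $\operatorname{ad}B(x)$. So the center of $\mathcal W$ is parallel, and by stability it consists of scalars. On $V_b$ we thus have $F=B\wedge B$ up to a constant scalar form, which vanishes because $c_1(\mathcal G_i)=0$. Hence $\operatorname{tr}F^2=\operatorname{tr}B^{\wedge4}=0$ on $V_b$. As the blocks are traceless, $F=0$. □

By claims 5 and 7, the line bundles $L\in\operatorname{Pic}^0T$ which map non-trivially to a general $\mathcal E_g$ form a fixed, finite, non-empty set. This set is $\Gamma$-invariant.

**Claim 8.** *These line bundles have finite order.*

*Proof.* If $e>1$, a subgroup of finite index in $\Gamma$ has a finite group of fixed points in $\operatorname{Pic}^0T$.

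Let $e=1$. The images of the maps $L\to\mathcal E_g$ are the general fibers of a coherent subsheaf of $\mathcal E$, obtained locally over $X_1$ from the relative evaluation map. Its determinant $\mathcal L$ restricts on $T$ to a positive power of $L$.

By averaging, $c_1(\mathcal L|_{X_N})$ is represented by a closed invariant $(1,1)$-form, that is, by a Hermitian form on $\mathfrak n/\mathfrak n'$. This form is unique, since exact invariant $2$-forms have no $(1,1)$-part. So it is $\Gamma$-invariant and therefore zero. Thus a power of $\mathcal L|_{X_N}$ comes from $H^1(X_N,\mathcal O)=H^1(\bar{\mathfrak n})$. It is trivial on $T$ because $V\subset N'$. □

By lemma 8 we may pass to a covering on which these line bundles are trivial. Then $\pi_*\mathcal E\ne0$. The evaluation map is injective, because by claim 7 a non-zero section of a very general $\mathcal E_g$ has no zeros. □

## 9. The classification

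We no longer assume $(*)$.

**Theorem 2.** *Let $G$ be a simply-connected complex Lie group with $G=G'$, let $\Gamma\subset G$ be any lattice, and let $X=G/\Gamma$. The following conditions are equivalent.*

1. *The image of $\Gamma$ in the semisimple quotient of $G$ satisfies $(*)$.*
2. *Every holomorphic vector bundle on $X$ admits a flat holomorphic connection.*
3. *Every reflexive coherent sheaf on $X$ is locally free and induced by an essentially antiholomorphic representation.*

*Under these conditions, isomorphism classes of holomorphic vector bundles of rank $r$ on $X$ correspond bijectively to conjugacy classes of essentially antiholomorphic representations $\Gamma\to GL(r,\mathbb C)$. Holomorphic homomorphisms of bundles correspond to homomorphisms of representations.*

*Proof.* Assume 1. By props. 4 and 5, $X$ and its finite coverings have no analytic subsets of codimension one or two. We show that every reflexive sheaf $\mathcal E\ne0$ is standard, by induction on $\dim G$ and then on the rank.

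On a finite covering $\mathcal E$ has a non-zero standard subsheaf $\mathcal E_1$. For semisimple $G$ this is prop. 4. Otherwise take $\mathcal E_1=\pi^*\pi_*\mathcal E$ from prop. 5; the sheaf $\pi_*\mathcal E$ is reflexive, hence standard by induction.

The sheaf $\mathcal E_2=(\mathcal E/\mathcal E_1)^{**}$ is standard by induction on the rank. It agrees with $\mathcal E/\mathcal E_1$ outside an analytic set of codimension at least three. Removing such a set does not change $H^1$ of a locally free sheaf [14]. So $\mathcal E$ agrees outside this set, and by reflexivity everywhere, with an extension of $\mathcal E_2$ by $\mathcal E_1$. By lemmas 7 and 1 it is standard. This proves 3, and the final assertions follow from section 2. Clearly 3 implies 2.

Assume that 1 fails. Then a finite covering of $X$ fibers over $X_0=SL(2,\mathbb C)/\Gamma_0$ for a torsion-free lattice $\Gamma_0$, and the fibers carry only constant holomorphic functions. It suffices to find a non-flat bundle on $X_0$. Its pull-back is then non-flat, as one sees by taking the direct image on $X_0$. The push-forward to $X$ is non-flat as well. Otherwise the pull-back, being a direct summand of a flat bundle, would have a holomorphic connection, and so would its direct image on $X_0$.

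If $X_0$ is not compact, then $H^1(\Gamma_0,\mathfrak{sl}_2(\mathbb C))\ne0$, by Thurston's deformations of cusped hyperbolic $3$-manifolds. Since $\mathfrak{sl}_2(\mathbb C)$ is a direct summand of $\mathcal O_0$, formula (9), whose derivation does not use $(*)$, gives non-flat line bundles.

If $X_0$ is compact, we use Serre's construction. The centralizer of a non-trivial element of $\Gamma_0$ has an elliptic curve as an orbit. Let $Y$ be a union of $j>\dim H^2(X_0,\mathcal O)$ general translates of this curve. They are disjoint and have trivial normal bundles, so there is an exact sequence
$$\operatorname{Ext}^1(\mathcal I_Y,\mathcal O)\to\mathbb C^j\to H^2(X_0,\mathcal O).$$
Choose a non-zero vector in the kernel of the second map, and discard the curves at which it vanishes. The corresponding extension is a vector bundle of rank two with a section vanishing exactly on the remaining curves. By fact 3 of section 2 it is not flat. □

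The assumption $G=G'$ cannot simply be omitted, as elliptic curves show.

**Corollary 1.** *Let $G$ be semisimple and let $\Gamma$ satisfy $(*)$. Then $H^1(X,E)=0$ for every holomorphic vector bundle $E$. Every holomorphic principal bundle over $X$, with any complex Lie group as structure group, is flat.*

*Proof.* The first assertion follows from thm. 2 and lemma 5. Hence the Atiyah class of a principal bundle vanishes. The sections of its Atiyah algebroid then form a finite-dimensional extension of $\mathfrak g$, and a Levi splitting is a flat connection. □

## References

[1] D. Akhiezer: Group actions on the Dolbeault cohomology of homogeneous manifolds. Math. Z. 226 (1997).

[2] A. Andreotti, H. Grauert: Théorèmes de finitude pour la cohomologie des espaces complexes. Bull. Soc. Math. France 90 (1962).

[3] S. Bando, Y.-T. Siu: Stable sheaves and Einstein-Hermitian metrics. In: Geometry and Analysis on Complex Manifolds. World Scientific, 1994.

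[4] I. Biswas: Principal bundles on compact complex manifolds with trivial tangent bundle. arXiv:1104.0996.

[5] I. Biswas, S. Dumitrescu, M. Lehn: On the stability of flat complex vector bundles over parallelizable manifolds. arXiv:1709.05951.

[6] A. Borel: Introduction aux groupes arithmétiques. Hermann, 1969.

[7] X. Chen, R. Wentworth: The nonabelian Hodge correspondence for balanced hermitian metrics of Hodge-Riemann type. arXiv:2106.09133.

[8] S. Donaldson: Boundary value problems for Yang-Mills fields. J. Geom. Phys. 8 (1992).

[9] M. Lübke, A. Teleman: The Kobayashi-Hitchin Correspondence. World Scientific, 1995.

[10] G. Margulis: Discrete Subgroups of Semisimple Lie Groups. Springer, 1991.

[11] Y. Matsushima: On the first Betti number of compact quotient spaces of higher-dimensional symmetric spaces. Ann. of Math. 75 (1962).

[12] N. Mok, Y.-T. Siu, S.-K. Yeung: Geometric superrigidity. Invent. Math. 113 (1993).

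[13] Y. Sakane: On compact complex parallelisable solvmanifolds. Osaka J. Math. 13 (1976).

[14] G. Scheja: Riemannsche Hebbarkeitssätze für Cohomologieklassen. Math. Ann. 144 (1961).

[15] C. Simpson: Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization. J. Amer. Math. Soc. 1 (1988).

[16] K. Uhlenbeck, S.-T. Yau: On the existence of Hermitian-Yang-Mills connections in stable vector bundles. Comm. Pure Appl. Math. 39 (1986).

[17] M. Verbitsky: Coherent sheaves on generic compact tori. arXiv:math/0310329.

[18] J. Winkelmann: Flat vector bundles over parallelizable manifolds. Forum Math. 13 (2001); arXiv:math/9705216.

[19] X. Zhang: Hermitian-Einstein metrics on holomorphic vector bundles over Hermitian manifolds. J. Geom. Phys. 53 (2005).

[20] C. Zhang, P. Zhang, X. Zhang: Higgs bundles over non-compact Gauduchon manifolds. arXiv:1804.08994.
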